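\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\newcommand{\E}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\rc}{\operatorname{rc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[$\cZ$-stability without the small boundary property]{$\cZ$-stability without the small boundary property for $\mathrm C^*$-algebras of minimal partial local homeomorphisms}
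\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a minimal local homeomorphism, defined on the complement of one point of a compact metric space, whose untwisted Cuntz--Pimsner algebra is stably finite and $\cZ$-stable, although the system has neither the small boundary property nor comparison. Thus an untwisted minimal principal amenable groupoid can have a classifiable $\mathrm C^*$-algebra and infinite dynamical dimension. We also twist the same system by a line bundle so that no finite tensor power of its $\mathrm C^*$-algebra is $\cZ$-stable. In both cases the obstruction is an Euler class in equivariant stable cohomotopy, which is nonzero by the Segal conjecture.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Simple, separable, unital, nuclear $\mathrm C^*$-algebras satisfying the UCT are classified by their Elliott invariant once they absorb the Jiang--Su algebra $\cZ$. For an algebra built from an amenable dynamical system, the other hypotheses can usually be read off from the system. The main problem is therefore to say what $\cZ$-stability means dynamically.

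The expected answer is the small boundary property. For a minimal homeomorphism, Elliott and Niu proved that it implies $\cZ$-stability of the crossed product \cite{EN17}. Forough, Jeong and Strung proved the same after twisting the homeomorphism by a line bundle, and for the associated orbit-breaking algebras \cite{FJS}. Whether regularity of the algebra conversely forces regularity of the dynamics has been asked repeatedly; see \cite{Kerr, KLTV, ENC}. For minimal homeomorphisms the answer is now known to be yes: OpenAI showed that the radius of comparison of the crossed product is half the mean dimension \cite{OAI}. Elliott and Niu extended this formula to free minimal actions of amenable groups with the uniform Rokhlin property and Cuntz comparison of open sets, and to simple AH algebras with diagonal maps \cite{EN26}. These results suggest that the converse might hold for the $\mathrm C^*$-algebra of every minimal principal amenable \'etale groupoid.

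We show that it does not. We work with Cuntz--Pimsner algebras $\cO(\sigma,\V)$, where $\sigma\colon X\setminus\{y\}\to X$ is a local homeomorphism and $\V$ is a line bundle over its domain. When $\sigma$ is the restriction of a homeomorphism, these are the algebras of \cite{FJS} with the orbit broken at $y$. The converse already fails for the trivial line bundle, in which case we write $\cO(\sigma)$.

\begin{theoremA}
For every $\epsilon\in(0,1/4]$ there are a compact metric space $X$, a point $y\in X$ and a local homeomorphism $\sigma\colon X\setminus\{y\}\to X$ whose orbit relation $R$ is a minimal principal amenable \'etale groupoid with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The untwisted algebra $\cO(\sigma)\cong \mathrm C^*(R)$ is a simple, unital, $\cZ$-stable AH algebra, and its tracial states form a Bauer simplex.
\item For every $f\in C(X,\mathbb R)$ there are an invariant probability measure $\mu$ and $c\in\mathbb R$ with $\mu(f^{-1}(c))\geq1-\epsilon$.
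\item $R$ has infinite dynamical dimension, and it has neither the small boundary property nor comparison. The pair $C(X)\subset\cO(\sigma)$ does not have uniform property $\Gamma$.
\end{enumerate}
\end{theoremA}

For minimal homeomorphisms, either of the two properties in (1), $\cZ$-stability or a Bauer simplex of traces, implies the small boundary property \cite{OAI, ENBauer}.

The relation $R$ comes from a tower of finite coverings whose monodromy groups are Heisenberg groups over large fields of characteristic two. Most sheets of each covering form a regular orbit. A Borsuk--Ulam theorem makes any given function constant on one such orbit, and this gives (2) and (3). The $\mathrm C^*$-algebra, on the other hand, sees the linear representation spanned by the sheets. Every irreducible representation other than a character occurs in the regular representation with large multiplicity. The characters factor through a small quotient, so a few additional sheets raise their multiplicities as well. This yields slow dimension growth. The argument needs nonabelian groups, and for these we obtain the Borsuk--Ulam theorem from Carlsson's solution of the Segal conjecture \cite{Car}.

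It is also shown in \cite{FJS} that the tensor product of two algebras of twisted minimal homeomorphisms is always $\cZ$-stable. This too fails for our system.

\begin{theoremB}
The system in Theorem A can be chosen so that there is a line bundle $\V$ over $X\setminus\{y\}$ for which $\cO(\sigma,\V)$ is a simple unital AH algebra and $\cO(\sigma,\V)^{\otimes k}$ has infinite radius of comparison for every $k\geq1$. In particular, none of these tensor powers is $\cZ$-stable.
\end{theoremB}

Several ingredients come from earlier work. The use of the Segal conjecture to prove Borsuk--Ulam theorems for $p$-groups goes back to \cite{BCP, Bar}. Borsuk--Ulam obstructions to markers and shift embeddings of non-minimal systems appear in \cite{TTY, DL}, and finite equivalence relations without small boundaries are discussed in \cite{ENunif}. We obtain simplicity from point evaluations, as Goodearl did \cite{Goo}. Euler classes as obstructions to comparison are due to Villadsen \cite{Vil}; see also \cite{HRW}.

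Our construction does not produce a group action. It leaves open the Phillips--Toms conjecture, and the converse discussed above, for free minimal actions of arbitrary amenable groups (see \cite[Section 6]{Gar}).

The paper is organized as follows. Section~\ref{sec:prelim} fixes the $\mathrm C^*$-algebraic and dynamical terminology, and Section~\ref{sec:euler} contains the topological input. We construct the system in Section~\ref{sec:system} and decompose its $\mathrm C^*$-algebras into homogeneous algebras in Section~\ref{sec:AH}. Theorem A is proved in Section~\ref{sec:Z} and Theorem B in Section~\ref{sec:TP}.

\section{\texorpdfstring{$\mathrm C^*$}{C*}-algebraic and dynamical preliminaries}\label{sec:prelim}

\subsection{Correspondences and Cuntz--Pimsner algebras}

Let $X$ be a compact metric space, $U\subset X$ an open set, $\sigma\colon U\to X$ a local homeomorphism and $\V$ a Hermitian line bundle over $U$. For compactly supported continuous sections $\xi,\eta$ of $\V$ and $f,g\in C(X)$, put
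\[
(f\xi g)(x)=f(x)\xi(x)g(\sigma(x)),\qquad
\langle\xi,\eta\rangle(x')=\sum_{\sigma(x)=x'}\langle\xi(x),\eta(x)\rangle .
\]
The completion is a $\mathrm C^*$-correspondence $\E$ over $C(X)$. We write $\cO(\sigma,\V)$ for its Cuntz--Pimsner algebra in the sense of \cite{Kat}; compare \cite{DKM}.

Let $\phi$ denote the left action. The algebra $\cO(\sigma,\V)$ is universal for representations of $\E$ that are covariant on the ideal
\[
J=\phi^{-1}(\mathcal K(\E))\cap(\ker\phi)^\perp .
\]
We use the gauge-invariant uniqueness theorem \cite[Theorem 6.4]{Kat}: a covariant representation that is injective on $C(X)$ and admits a gauge action induces a faithful representation of $\cO(\sigma,\V)$.

For a unital, stably finite, nuclear $\mathrm C^*$-algebra $A$, the \emph{radius of comparison} $\rc(A)$ is the infimum of those $r\geq0$ with the following property: if $a,b\in M_\infty(A)_+$ satisfy $d_\tau(a)+r<d_\tau(b)$ for all tracial states $\tau$, then $a$ is Cuntz subequivalent to $b$. If $A$ is also simple and $\cZ$-stable, then $\rc(A)=0$ \cite{Ror}.

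\subsection{The small boundary property, dimension and comparison}

Let $R$ be an \'etale equivalence relation on $X$. A Borel probability measure $\mu$ on $X$ is \emph{invariant} if the source and range of every open bisection have the same measure. The invariant measures form a weak$^*$ compact set $\mathcal M(R)$, which we assume to be nonempty.

\begin{definition}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $R$ has the \emph{small boundary property} if the open sets $V$ with $\mu(\partial V)=0$ for all $\mu\in\mathcal M(R)$ form a basis for the topology of $X$.
\item The \emph{dynamical dimension} of $R$ is
\[
\dim(X,R)=\sup_{\mathcal U}\ \inf_{\mathcal W\succ\mathcal U}\ \sup_{\mu\in\mathcal M(R)}\Big(\sum_{V\in\mathcal W}\mu(V)-1\Big),
\]
where $\mathcal U$ runs over the finite open covers of $X$ and $\mathcal W$ over their finite open refinements.
\item $R$ has \emph{comparison} if the following holds whenever $T$ is compact, $V$ is open and $\mu(T)<\mu(V)$ for all $\mu\in\mathcal M(R)$: there are finitely many open bisections whose sources cover $T$ and whose ranges are pairwise disjoint subsets of $V$.
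\end{enumerate}
\end{definition}

These are the direct analogues of the notions for group actions in \cite{LW}, \cite{Mey} and \cite{Kerr}, respectively.

\begin{lemma}\label{lem:SBP}
If $R$ has the small boundary property, then $\dim(X,R)=0$.
\end{lemma}

\begin{proof}
Given $\mathcal U$, cover $X$ by open sets $V_1,\dots,V_k$ with null boundaries, each with closure contained in a member of $\mathcal U$. The closed sets $K_i=\overline{V_i}\setminus\bigcup_{j<i}V_j$ cover $X$ and overlap only in null sets, so $\sum_i\mu(K_i)=1$ for all $\mu\in\mathcal M(R)$. Let $K_i^\delta$ be the closed $\delta$-neighbourhood of $K_i$. The functions $\mu\mapsto\sum_i\mu(K_i^\delta)$ are upper semicontinuous and decrease to $1$ as $\delta\to0$, uniformly by Dini's theorem. For small $\delta$ the interiors of the $K_i^\delta$ form a refinement of $\mathcal U$.
\end{proof}

Uniform property $\Gamma$ for the pair $C(X)\subset \mathrm C^*(R)$ is defined in \cite[Section 3]{KLTV}. Every invariant measure induces a tracial state, so the definition provides, for each $\delta>0$, a continuous $f\colon X\to[0,1]$ with
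\begin{equation}\label{eq:Gamma}
\int(f-f^2)\,d\mu<\delta\quad\text{and}\quad\Big|\int f\,d\mu-\frac12\Big|<\delta\qquad\text{for all }\mu\in\mathcal M(R).
\end{equation}
This is the only consequence we need.

\section{Euler classes and the Segal conjecture}\label{sec:euler}

Let $G$ be a finite group, $Z$ a finite $G$-CW complex and $W$ a finite-dimensional real representation of $G$, with one-point compactification $S^W$. The equivariant stable cohomotopy group of $Z$ in degree $W$ is
\[
\pi_G^W(Z)=\operatorname*{colim}_V\,[S^V\wedge Z_+,\,S^V\wedge S^W]^G,
\]
where $V$ runs over the finite-dimensional subrepresentations of a countably infinite multiple of the regular representation. It is a finitely generated abelian group and a module over the Burnside ring $A(G)$. We refer to \cite{tD, LMS} for this background.

The \emph{Euler class} $e(W)\in\pi_G^W(Z)$ is represented by the map sending $Z$ to $0\in S^W$. It is natural in $Z$. It vanishes if there is a $G$-map $g\colon Z\to W$ without zeros, because the maps $tg$, for $0\leq t\leq\infty$, then form a null-homotopy. We say that $e(W)$ is \emph{essential on $Z$} if no odd multiple of it is zero. For example, if $G$ is trivial, $Z$ is a point and $W=0$, then $e(W)=1\in\mathbb Z$ is essential.

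Let $E_NG$ be the join of $N+1$ copies of $G$. It is a finite free $G$-CW complex of dimension $N$. Let $I\subset A(G)$ be the augmentation ideal. We use the Segal conjecture in the following form.

\begin{theorem}[\cite{Car}, \cite{AHJM}]\label{thm:Segal}
The projections $Z\times E_NG\to Z$ induce an isomorphism
\[
\varprojlim_j\ \pi_G^W(Z)/I^j\pi_G^W(Z)\ \cong\ \varprojlim_N\ \pi_G^W(Z\times E_NG).
\]
\end{theorem}

\begin{lemma}\label{lem:step}
Let $G=\Gamma\times\Lambda$ be a finite $2$-group, $W$ a representation of $G$, and $Z$ a finite $\Gamma$-CW complex on which $\Lambda$ acts trivially. Suppose that the $\Gamma$-equivariant Euler class $e(W^\Lambda)$ is essential on $Z$. Then $e(W)$ is essential on $Z\times E_NG$ for all sufficiently large $N$.
\end{lemma}

\begin{proof}
We first note that $I^r\subset2A(G)$ for some $r$. Counting fixed points of subgroups embeds $A(G)$ in a finite product $\prod\mathbb Z$, and the image contains $|G|\prod\mathbb Z$. As $G$ is a $2$-group, all coordinates of an element of $I$ are even. Thus any $r$ with $2^r\geq2|G|$ will do.

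If $e(W)$ is essential on $Z\times E_NG$ for one $N$, then by restriction it is essential for all larger $N$. So suppose that its image in $\pi^W_G(Z\times E_NG)$ has odd order for every $N$. The elements of odd order form a uniquely $2$-divisible subgroup. Hence the image of $e(W)$ in the inverse limit is divisible by $2^j$ for every $j$. By Theorem~\ref{thm:Segal} and the inclusion $I^{rj}\subset2^jA(G)$, it follows that
\[
e(W)\in 2^j\pi_G^W(Z)\qquad\text{for every }j.
\]
Restricting representatives to $\Lambda$-fixed points defines a group homomorphism $\pi_G^W(Z)\to\pi_\Gamma^{W^\Lambda}(Z)$ which takes $e(W)$ to $e(W^\Lambda)$. So $e(W^\Lambda)$ is divisible by every power of $2$ in a finitely generated abelian group. It therefore has odd order, contrary to assumption.
\end{proof}

\section{A minimal local homeomorphism from a tower of coverings}\label{sec:system}

\subsection{The groups and the base spaces}

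Fix $\epsilon\in(0,1/4]$ and a power of two $L\geq2/\epsilon$. For $q$ a power of two, the Heisenberg group over $\mathbb F_q$ is the group of upper unitriangular $3\times3$ matrices with entries in $\mathbb F_q$. It has order $q^3$, and the quotient by its centre is abelian of order $q^2$. Each irreducible complex representation is either a character of this quotient or has dimension $q$.

We choose inductively groups $\Lambda_n$, finite $\Lambda_n$-sets $F_n$ and integers $N_n\geq1$. For $0\leq m\leq n$ we write
\[
\Gamma_{m,n}=\prod_{j=m+1}^n\Lambda_j,\qquad
\Omega_{m,n}=\prod_{j=m+1}^nF_j,\qquad
Z_{m,n}=\prod_{j=m+1}^nE_{N_j}\Lambda_j .
\]
Empty products are points, and we omit the index $m$ when it is $0$.

Suppose the choices have been made for all indices less than $n$. Take a power of two $M_n\geq n(N_1+\dots+N_{n-1})$ and put $q_n=2^nLM_n$. Let $\Lambda_n$ be the Heisenberg group over $\mathbb F_{q_n}$, let $C_n$ be its centre, and set
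\[
F_n=\Lambda_n\ \sqcup\ \big(\Lambda_n/C_n\times\{1,\dots,M_n\}\big)\ \sqcup\ \{*\}.
\]
The group $\Lambda_n$ acts by left translation on the first two pieces and fixes $*$. With $t_n=|\Lambda_n|/|F_n|$ we have
\begin{equation}\label{eq:t}
1-t_n\leq\frac{2M_n}{q_n}\leq\frac{\epsilon}{2^n},\qquad\text{and hence}\qquad\prod_nt_n\geq1-\epsilon .
\end{equation}

Finally, choose $N_n$ so large that the following holds.
\begin{enumerate}[label=\textup{(E)}]
\item Let $0\leq m<n$ and $1\leq k\leq n$, and let $W$ be a real representation of $\Gamma_{m,n}^k$ with $\dim W\leq2n|\Omega_n|^n$. If $e(W^{\Lambda_n^k})$ is essential on $Z_{m,n-1}^k$, then $e(W)$ is essential on $Z_{m,n}^k$.
\end{enumerate}
This is possible. Up to isomorphism there are finitely many triples $(m,k,W)$. For each, apply Lemma~\ref{lem:step} to $G=\Gamma_{m,n-1}^k\times\Lambda_n^k$ and $Z=Z_{m,n-1}^k$. The $k$ projections $G\to\Lambda_n$ induce a $G$-map $E_NG\to(E_N\Lambda_n)^k$. So a class that is essential on $Z\times E_NG$ is essential on $Z\times(E_N\Lambda_n)^k$.

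\begin{proposition}\label{prop:BU}
Let $0\leq m<n$ and $1\leq k\leq m+1$. Let $W$ be a real representation of $\Gamma_{m,n}^k$, and for $m\leq j\leq n$ let $W_j$ be the subspace fixed by $\Gamma_{j,n}^k$. Suppose that $W_m=0$ and that $\dim W_j\leq2j|\Omega_j|^j$ for $m<j\leq n$. Then every continuous equivariant map $Z_{m,n}^k\to W$ has a zero.
\end{proposition}

\begin{proof}
The class $e(W_m)=1$ is essential on the point $Z_{m,m}^k$. Each $W_j$ is a representation of $\Gamma_{m,j}^k$, and $W_j^{\Lambda_j^k}=W_{j-1}$. By (E) and induction, $e(W_j)$ is essential on $Z_{m,j}^k$ for all $j$. In particular $e(W)\neq0$ on $Z_{m,n}^k$.
\end{proof}

Put $Z_\infty=\prod_jE_{N_j}\Lambda_j$, and write $z|_n$ for the first $n$ coordinates of a point $z$. Choose points $w_n\in Z_n$ such that $\{w_n|_m: n\geq m\}$ is dense in $Z_m$ for every $m$. For instance, one can truncate a sequence in $Z_\infty$ all of whose tails are dense.

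\subsection{The coverings}

Let $\gamma=(\lambda_1,\dots,\lambda_n)\in\Gamma_n$ act on $\omega\in\Omega_{m,n}$ by
\begin{equation}\label{eq:action}
(\gamma\omega)_j=\begin{cases}\lambda_j\omega_j&\text{if }\omega_i\in\Lambda_i\text{ for all }j<i\leq n,\\ \omega_j&\text{otherwise.}\end{cases}
\end{equation}
This is an action, since each $\Lambda_i\subset F_i$ is invariant. Put
\[
Y_{m,n}=(Z_n\times\Omega_{m,n})/\Gamma_n,\qquad X_n=Y_{0,n},\qquad B_n=Y_{n,n}=Z_n/\Gamma_n .
\]
The action of $\Gamma_n$ on $Z_n$ is free. Thus $B_n$ is a finite CW complex of dimension $N_1+\dots+N_n$, and for $l\leq m$ the equivariant projection $\Omega_{l,n}\to\Omega_{m,n}$ induces a covering $Y_{l,n}\to Y_{m,n}$ with $|\Omega_{l,m}|$ sheets.

For $m<n$ define a continuous surjection $Y_{m,n}\to Y_{m,n-1}$ by
\begin{equation}\label{eq:bond}
[(z,z'),(\omega,f)]\longmapsto\begin{cases}[z,\omega]&\text{if }f\in\Lambda_n,\\ [w_{n-1},\omega]&\text{if }f\in F_n\setminus\Lambda_n,\end{cases}
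\end{equation}
where $z\in Z_{n-1}$, $z'\in E_{N_n}\Lambda_n$ and $\omega\in\Omega_{m,n-1}$. It is well defined because, by \eqref{eq:action}, the group $\Gamma_n$ moves $\omega$ through $\Gamma_{n-1}$ in the first case and does not move it in the second. These maps commute with the coverings and are bijective on their fibres. Let
\[
Y_m=\varprojlim_nY_{m,n},\qquad X=Y_0 .
\]
Then, for $l\leq m\leq n$, the map $Y_l\to Y_m$ is the pullback of the covering $Y_{l,n}\to Y_{m,n}$. We have obtained a tower of finite coverings $X\to Y_1\to Y_2\to\cdots$ of compact metrizable spaces.

Let $R_n=X\times_{Y_n}X$. This is a compact \'etale equivalence relation, and it is clopen in $R_{n+1}$. Hence
\[
R=\bigcup_nR_n,
\]
with the inductive limit topology, is a principal amenable \'etale groupoid. Write $x_n$ for the image of $x\in X$ in $X_n$. The map $x\mapsto x_n$ takes each $R_n$-class bijectively onto a set $\{[z,\omega]:\omega\in\Omega_n\}$.

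For $\mu\in\mathcal M(R)$ and a Borel set $V\subset X$, invariance gives
\begin{equation}\label{eq:count}
\mu(V)=\frac1{|\Omega_n|}\int|V\cap R_n(x)|\,d\mu(x),
\end{equation}
where $R_n(x)$ is the class of $x$. Conversely, if $\mu_n$ is the uniform probability measure on some $R_n$-class, then every weak$^*$ limit point of $(\mu_n)$ lies in $\mathcal M(R)$.

For a $\Gamma_n$-invariant set $S\subset\Omega_n$, let $X(S)$ be the clopen set of those $x$ for which $x_n\in(Z_n\times S)/\Gamma_n$. By \eqref{eq:count},
\begin{equation}\label{eq:clopen}
\mu(X(S))=|S|/|\Omega_n|\qquad\text{for all }\mu\in\mathcal M(R).
\end{equation}

\begin{lemma}\label{lem:minimal}
The groupoid $R$ is minimal.
\end{lemma}

\begin{proof}
Let $x\in X$ and let $V\subset X_m$ be nonempty and open. There are $n\geq m$ and $\omega\in\Omega_m$ with $[w_n|_m,\omega]\in V$. The class $R_{n+1}(x)$ contains a point $x'$ with $x'_{n+1}=[z,(\omega,1,\dots,1,*)]$ for some $z$, where $1$ denotes the identity of the relevant group. By \eqref{eq:bond}, $x'_m=[w_n|_m,\omega]\in V$.
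\end{proof}

\subsection{The local homeomorphism}

The point $(*,\dots,*)\in\Omega_n$ is fixed by $\Gamma_n$. Let $T_n\subset X$ be the corresponding clopen set, with $T_0=X$. If $x\in T_{n+1}$, then $x_n=[w_n,(*,\dots,*)]$. Hence the sets $T_n$ decrease to a single point $y$. They decrease strictly, so $y$ is not isolated.

Each $R_n$-class meets $T_n$ exactly once. Let $r_n(x)$ be the point of $T_n\cap R_n(x)$. Since $T_n\to Y_n$ is a homeomorphism, $r_n\colon X\to T_n$ is a covering. Define
\[
\sigma\colon X\setminus\{y\}\to X,\qquad \sigma(x)=r_n(x)\quad\text{for }x\in T_{n-1}\setminus T_n .
\]
This is a local homeomorphism. Its graph is the union of the sets $R_n\cap((T_{n-1}\setminus T_n)\times T_n)$, and so it is open in $R$.

Let $k_n(x)$ be the number of $j\leq n$ with $r_{j-1}(x)\notin T_j$. The function $k_n$ is locally constant, and $r_n(x)=\sigma^{k_n(x)}(x)$. Hence the graph of $\sigma$ generates $R$; that is, $R$ is the orbit relation of $\sigma$. For $(x,x')\in R_n$, the integer
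\begin{equation}\label{eq:cocycle}
\ell(x,x')=k_n(x)-k_n(x')
\end{equation}
does not change when $n$ is increased. It defines a continuous cocycle on $R$ with $\ell(x,\sigma(x))=1$.

\section{Homogeneous decomposition of the Cuntz--Pimsner algebras}\label{sec:AH}

We treat the twisted and untwisted algebras together. Let $P_n$ be the projection of $\ell^2(F_n)$ onto $\ell^2(\Lambda_n)$.

\begin{definition}
A \emph{monomial sequence} is a sequence $v=(v^{(n)})$ of unitary representations of $\Lambda_n$ on $\ell^2(F_n)$ such that $v^{(n)}_\lambda\delta_f\in\mathbb T\delta_{\lambda f}$ for all $f\in F_n$, and $v^{(n)}_\lambda\delta_f=\delta_{\lambda f}$ for $f\in\Lambda_n$. It is \emph{untwisted} if every $v^{(n)}$ is the permutation representation.
\end{definition}

Fix a monomial sequence $v$. Let $H_n=\ell^2(\Omega_n)=H_{n-1}\otimes\ell^2(F_n)$, and define representations $u^{(n)}$ of $\Gamma_n$ on $H_n$ inductively by
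\begin{equation}\label{eq:u}
u^{(n)}_{(\gamma,\lambda)}=u^{(n-1)}_\gamma\otimes v^{(n)}_\lambda P_n+1\otimes v^{(n)}_\lambda(1-P_n).
\end{equation}
They permute the coordinate lines according to \eqref{eq:action}. Let $A_n$ be the algebra of continuous functions $a\colon Z_n\to\End(H_n)$ such that
\[
a(\gamma z)=u^{(n)}_\gamma a(z)(u^{(n)}_\gamma)^*\qquad(\gamma\in\Gamma_n,\ z\in Z_n).
\]
This is the endomorphism algebra of the vector bundle $(Z_n\times H_n)/\Gamma_n$ over $B_n$. The formula
\begin{equation}\label{eq:phi}
\varphi_n(a)(z,z')=a(z)\otimes P_n+a(w_{n-1})\otimes(1-P_n)
\end{equation}
defines an injective unital $^*$-homomorphism $\varphi_n\colon A_{n-1}\to A_n$. We write $A_v=\varinjlim(A_n,\varphi_n)$.

\begin{proposition}\label{prop:CP}
There is a Hermitian line bundle $\V$ over $X\setminus\{y\}$ with $A_v\cong\cO(\sigma,\V)$. If $v$ is untwisted, then $A_v\cong \mathrm C^*(R)\cong\cO(\sigma)$, and the last isomorphism is the identity on $C(X)$.
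\end{proposition}

\begin{proof}
Conjugation by $u^{(n)}$ permutes the lines spanned by the matrix units $e_{\omega,\omega'}\in\End(H_n)$. These lines therefore descend to a Fell line bundle over
\[
X_n\times_{B_n}X_n=(Z_n\times\Omega_n\times\Omega_n)/\Gamma_n,
\]
whose convolution algebra is $A_n$. Let $\LL_n$ be its pullback to $R_n$. Conjugation by $v^{(n)}_\lambda$ takes $e_{f,f}$ exactly to $e_{\lambda f,\lambda f}$. So the rule $e_{\omega,\omega'}\otimes e_{f,f}\mapsto e_{\omega,\omega'}$ gives a multiplicative identification $\LL_n|_{R_{n-1}}\cong\LL_{n-1}$. We obtain a Fell line bundle $\LL$ over $R$, which is trivial when $v$ is untwisted.

Pulling back sections embeds each $A_n$ in $\mathrm C^*(R,\LL)$, and \eqref{eq:bond} shows that the resulting inclusion $A_{n-1}\subset A_n$ is \eqref{eq:phi}. For $n\geq m$, the set $X_n\times_{Y_{m,n}}X_n$ is clopen in $X_n\times_{B_n}X_n$, and its preimage in $R_n$ is $R_m$. Moreover $R_m$ is the inverse limit of these sets. Hence every continuous section over $R_m$ is a uniform limit of elements of $\bigcup_nA_n$ supported on $R_m$. On such sections the $\mathrm C^*$-norm is at most $|\Omega_m|$ times the supremum norm. Thus $A_v\cong \mathrm C^*(R,\LL)$.

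Now let $\V_x=\LL_{(x,\sigma(x))}$. A compactly supported section $\xi$ of $\V$ may be regarded as a section $t(\xi)$ of $\LL$ supported on the graph of $\sigma$. The convolution formula gives $t(f\xi g)=ft(\xi)g$ and $t(\xi)^*t(\eta)=\langle\xi,\eta\rangle$. So $t$, together with the inclusion of $C(X)$, is a representation of $\E$.

The left action is injective, since $y$ is not isolated. If $\sigma$ is injective on the support of $\xi$, then $|\xi|^2$ acts as the rank-one operator $\theta_{\xi,\xi}$, and $t(\xi)t(\xi)^*=|\xi|^2$. Such functions span a dense subspace of $C_0(X\setminus\{y\})$. On the other hand, the diagonal matrix coefficients of a compact operator on $\E$ vanish at infinity on $X\setminus\{y\}$. So a function acting compactly vanishes at $y$. Therefore $J=C_0(X\setminus\{y\})$ and the representation is covariant.

The representation generates $\mathrm C^*(R,\LL)$, because the graph of $\sigma$ is open and generates $R$. The cocycle \eqref{eq:cocycle} provides a gauge action. The gauge-invariant uniqueness theorem completes the proof.
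\end{proof}

\begin{proposition}\label{prop:simple}
The algebra $A_v$ is a simple, separable, unital, infinite-dimensional AH algebra. Its tracial states form a Bauer simplex with extreme boundary $\varprojlim B_n$.
\end{proposition}

\begin{proof}
Let $a\in A_m$ be nonzero, and choose $n\geq m$ with $a(w_n|_m)\neq0$. By \eqref{eq:phi}, the image of $a$ in $A_n$ is nonzero at $w_n$, so its image in $A_{n+1}$ is nonzero at every point. That image is full, as $A_{n+1}$ is homogeneous. Hence $A_v$ is simple. The other assertions in the first sentence are clear.

We have $\Aff T(A_n)=C(B_n,\mathbb R)$. If $\mathrm{pr}\colon B_n\to B_{n-1}$ is the projection, then $\varphi_n$ induces
\[
h\longmapsto t_n\,h\circ\mathrm{pr}+(1-t_n)\,h([w_{n-1}]).
\]
This differs in norm from $h\mapsto h\circ\mathrm{pr}$ by at most $2(1-t_n)$, which is summable by \eqref{eq:t}. So the identity maps approximately intertwine the two systems of order unit spaces, and $\Aff T(A_v)\cong C(\varprojlim B_n,\mathbb R)$.
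\end{proof}

\section{\texorpdfstring{$\cZ$}{Z}-stability without the small boundary property}\label{sec:Z}

We have no bound on the dimension of $B_n$ in terms of the matrix size of $A_n$. In the untwisted case, however, the connecting maps factor through algebras of small dimension ratio.

\begin{theorem}\label{thm:Z}
The algebra $\cO(\sigma)$ is $\cZ$-stable.
\end{theorem}

\begin{proof}
Let $v$ be untwisted. Let $S_n\subset A_n$ consist of the functions on $Z_{n-1}\times E_{N_n}\Lambda_n$ that do not depend on the second variable. By \eqref{eq:phi} we have $\varphi_n(A_{n-1})\subset S_n$, so $\cO(\sigma)\cong\varinjlim S_n$.

Decompose $H_n$ as a representation of $\Lambda_n\times\Gamma_{n-1}$:
\[
H_n=\bigoplus_{\kappa}\kappa\otimes K_\kappa .
\]
Here $\kappa$ runs over the irreducible representations of $\Lambda_n$, and $K_\kappa$ is a representation of $\Gamma_{n-1}$. The values of an element of $S_n$ commute with $\Lambda_n$. By Schur's lemma,
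\[
S_n\cong\bigoplus_\kappa C\big(Z_{n-1},\End(K_\kappa)\big)^{\Gamma_{n-1}} .
\]
The summand indexed by $\kappa$ is the endomorphism algebra of a vector bundle of rank $\dim K_\kappa$ over $B_{n-1}$.

By \eqref{eq:u}, $\Lambda_n$ acts on $H_n$ as $1\otimes v^{(n)}$. So $\dim K_\kappa$ is at least the multiplicity of $\kappa$ in $\ell^2(F_n)$. If $\kappa$ has dimension $q_n$, it occurs $q_n\geq M_n$ times in $\ell^2(\Lambda_n)$. Otherwise $\kappa$ is a character of $\Lambda_n/C_n$, and it occurs in each of the $M_n$ copies of $\ell^2(\Lambda_n/C_n)$. In either case
\[
\frac{\dim B_{n-1}}{\dim K_\kappa}\leq\frac{N_1+\dots+N_{n-1}}{M_n}\leq\frac1n .
\]
Thus $\cO(\sigma)$ has slow dimension growth. A simple, separable, unital, infinite-dimensional ASH algebra with slow dimension growth is $\cZ$-stable, by results of Toms and Winter \cite[Corollary 1.3]{Toms}, \cite{Win}.
\end{proof}

We turn to the dynamics. Recall that $\mu(T_m)=1/|\Omega_m|$ for all $\mu\in\mathcal M(R)$.

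\begin{theorem}\label{thm:level}
Let $m\geq0$, let $d=(m+1)|\Omega_m|$, and let $f\colon T_m\to\mathbb R^d$ be continuous. Then there are $\mu\in\mathcal M(R)$ and $c\in\mathbb R^d$ such that
\[
\mu(f^{-1}(c))\geq(1-\epsilon)\mu(T_m).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:bond}, there is a continuous map $\psi\colon Z_\infty\to T_m$ with
\[
\psi(z)_l=[z|_l,(\underbrace{*,\dots,*}_{m},1,\dots,1)]\qquad(l\geq m).
\]
Let $n>m$ and $\gamma\in\Gamma_{m,n}$. For $l\geq n$, equation \eqref{eq:action} gives
\[
\psi(\gamma^{-1}z)_l=[z|_l,(*,\dots,*,\gamma,1,\dots,1)].
\]
So $\psi$ maps the orbit $\Gamma_{m,n}z$ injectively into $R_n(\psi(z))$.

Let $D_n$ be the closed set of those $z\in Z_\infty$ for which $f\circ\psi$ is constant on $\Gamma_{m,n}z$. We claim that $D_n$ is nonempty. Regard $Z_{m,n}$ as a subset of $Z_\infty$ by fixing the other coordinates. Let $W$ be the space of functions $\Gamma_{m,n}\to\mathbb R^d$ with mean zero, with the action by left translation. Send $z\in Z_{m,n}$ to the function $\gamma\mapsto f(\psi(\gamma^{-1}z))$ minus its mean. This is an equivariant map $Z_{m,n}\to W$. In the notation of Proposition~\ref{prop:BU}, with $k=1$, we have $W_m=0$ and
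\[
\dim W_j\leq d\,|\Gamma_{m,j}|\leq j|\Omega_j|\qquad(m<j\leq n).
\]
So the map has a zero, which proves the claim.

The sets $D_n$ decrease. Choose $z\in\bigcap_nD_n$ and put $c=f(\psi(z))$. If $\mu_n$ is the uniform probability measure on $R_n(\psi(z))$, then by \eqref{eq:t}
\[
\mu_n(f^{-1}(c))\geq\frac{|\Gamma_{m,n}|}{|\Omega_n|}=\frac{t_{m+1}\cdots t_n}{|\Omega_m|}\geq\frac{1-\epsilon}{|\Omega_m|}.
\]
Since $f^{-1}(c)$ is closed, any limit point $\mu$ of $(\mu_n)$ has the required property.
\end{proof}

\begin{corollary}\label{cor:cover}
Let $V_1,\dots,V_k$ be open sets covering $T_m$, and suppose that $\mu(V_i)\leq\mu(T_m)/4$ for all $i$ and all $\mu\in\mathcal M(R)$. Then there is $\mu\in\mathcal M(R)$ with
\[
\sum_{i=1}^k\mu(V_i)>\frac{m+1}4 .
\]
\end{corollary}

\begin{proof}
Let $d=(m+1)|\Omega_m|$. Choose $a_1,\dots,a_k\in\mathbb R^d$ such that any $d+1$ or fewer of them are affinely independent. Let $(h_i)$ be a partition of unity on $T_m$ subordinate to $(V_i)$. Apply Theorem~\ref{thm:level} to $f=\sum_ih_ia_i$ to obtain $\mu$ and $c$.

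Let $Q$ be the set of points of $T_m$ lying in more than $(d+1)/2$ of the $V_i$. If $x,x'\in f^{-1}(c)\setminus Q$, the equation $f(x)=f(x')$ involves at most $d+1$ of the $a_i$. Hence $h_i(x)=h_i(x')$ for all $i$. It follows that $f^{-1}(c)\setminus Q$ lies in a single $V_i$, and so
\[
\mu(Q)\geq\big(1-\epsilon-\tfrac14\big)\mu(T_m)\geq\tfrac12\mu(T_m).
\]
Therefore $\sum_i\mu(V_i)\geq\frac{d+1}2\mu(Q)>\frac d4\mu(T_m)=\frac{m+1}4$.
\end{proof}

\begin{proof}[Proof of Theorem A]
We saw in Section~\ref{sec:system} that $R$ is the orbit relation of $\sigma$ and is minimal, principal and amenable. Part (1) follows from Propositions~\ref{prop:CP} and~\ref{prop:simple} and Theorem~\ref{thm:Z}. Part (2) is the case $m=0$ of Theorem~\ref{thm:level}. It remains to prove (3).

\emph{Dimension and the small boundary property.} Fix $m$. As $X\to Y_{m+1}$ is a covering, there is a finite open cover $\mathcal U$ of $X$ whose members meet each $R_{m+1}$-class at most once. By \eqref{eq:count}, every member of a refinement of $\mathcal U$ has measure at most $1/|\Omega_{m+1}|\leq\mu(T_m)/4$ for all $\mu\in\mathcal M(R)$. Corollary~\ref{cor:cover} gives $\dim(X,R)\geq(m+1)/4-1$. Hence $\dim(X,R)=\infty$, and the small boundary property fails by Lemma~\ref{lem:SBP}.

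\emph{Comparison.} For $\omega\in\Omega_3$ and $1\leq i\leq M_4$, the set $\{\omega\}\times(\Lambda_4/C_4\times\{i\})$ is a $\Gamma_4$-invariant subset of $\Omega_4$. Let $V_{\omega,i}\subset X$ be the corresponding clopen set, and let $V$ be the disjoint union of these sets. For all $\mu\in\mathcal M(R)$, equation \eqref{eq:clopen} gives
\[
\mu(V_{\omega,i})=\frac{q_4^2}{|F_4|}\,\mu(T_3)\leq\frac{\mu(T_3)}4
\]
and
\[
\mu(V)=\frac{M_4q_4^2}{|F_4|}\geq\frac{M_4}{2q_4}=\frac1{32L}>\frac1{(8L)^3}\geq\mu(T_3).
\]
Suppose that there were finitely many open bisections with sources covering $T_3$ and with pairwise disjoint ranges in $V$. Let $V'_{\omega,i}$ be the open set of points that one of them sends into $V_{\omega,i}$. These sets cover $T_3$, and $\mu(V'_{\omega,i})\leq\mu(V_{\omega,i})$ because the ranges are disjoint. So $\sum_{\omega,i}\mu(V'_{\omega,i})\leq1$ for all $\mu\in\mathcal M(R)$. This contradicts Corollary~\ref{cor:cover} with $m=3$.

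\emph{Uniform property $\Gamma$.} Suppose $f$ satisfies \eqref{eq:Gamma}, and take $\mu$ and $c$ from (2). Then $\frac34(c-c^2)<\delta$ and $|\int f\,d\mu-c|\leq\frac14$. The second inequality gives $|c-\frac12|<\frac14+\delta$, which is incompatible with the first when $\delta$ is small.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:Z} needs nonabelian groups. If $\Lambda_n$ were abelian, then every irreducible representation would occur once in $\ell^2(\Lambda_n)$, and raising all the multiplicities would take at least $|\Lambda_n|$ further sheets. This would destroy \eqref{eq:t}. For a nonabelian $2$-group, on the other hand, the mod $2$ cohomological Euler class of the reduced regular representation is nilpotent, by a theorem of Serre \cite{Ser}. This is why we work in stable cohomotopy.
\end{remark}

\section{Tensor products}\label{sec:TP}

We now twist the additional sheets so that they carry no invariant vectors. For each $n$, choose nontrivial characters $\chi_n\colon C_n\to\{\pm1\}$ and $\vartheta_n\colon\Lambda_n\to\{\pm1\}$. Let $v^{(n)}$ be the regular representation on $\ell^2(\Lambda_n)$, the induced representation $\operatorname{Ind}_{C_n}^{\Lambda_n}\chi_n$ on each copy of $\ell^2(\Lambda_n/C_n)$, and $\vartheta_n$ on $\mathbb C\delta_*$. This is a monomial sequence. Let $\V$ be the line bundle given by Proposition~\ref{prop:CP}.

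The only vectors fixed by $v^{(n)}$ are the multiples of $\zeta_n=\sum_{\lambda\in\Lambda_n}\delta_\lambda$. By \eqref{eq:u}, the group $\Gamma_{n-1}$ acts on $H_n^{\Lambda_n}=H_{n-1}\otimes\zeta_n$ through $u^{(n-1)}$. Induction gives
\begin{equation}\label{eq:fixed}
H_n^{\Gamma_{j,n}}=H_j\otimes\zeta_{j+1}\otimes\dots\otimes\zeta_n\qquad(0\leq j\leq n).
\end{equation}

\begin{proof}[Proof of Theorem B]
By Propositions~\ref{prop:CP} and~\ref{prop:simple}, $\cO(\sigma,\V)\cong A_v$ is a simple unital AH algebra. Fix $k\geq1$ and $m\geq k$. The projection of $H_{m+1}$ onto $H_m\otimes\zeta_{m+1}$ commutes with $\Gamma_{m+1}$, so it defines a constant function $p\in A_{m+1}$. For $n>m$ its image in $A_n$ is the constant function $p\otimes1$. Put $P=p^{\otimes k}\in A_v^{\otimes k}$. Every tracial state $\tau$ satisfies $\tau(P)=|F_{m+1}|^{-k}<1/2$, and hence
\begin{equation}\label{eq:gap}
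\tau(P)+\frac m2<(m+1)\,\tau(1-P).
\end{equation}

Suppose that $P$ is subequivalent to the direct sum of $m+1$ copies of $1-P$. Then this already holds over $A_n^{\otimes k}$ for some $n>m$. A partial isometry implementing it is a $\Gamma_n^k$-equivariant continuous family of isometries
\[
s(z)\colon PH_n^{\otimes k}\longrightarrow W:=\big((1-P)H_n^{\otimes k}\big)^{\oplus(m+1)},\qquad z\in Z_n^k .
\]
By \eqref{eq:fixed}, the subspace of $H_n^{\otimes k}$ fixed by $\Gamma_{m,n}^k$ is nonzero and is contained in the range of $P$. Let $\zeta$ be a unit vector in it. If we fix the coordinates in $Z_m^k$, then $z\mapsto s(z)\zeta$ is a $\Gamma_{m,n}^k$-equivariant map $Z_{m,n}^k\to W$ without zeros. But, in the notation of Proposition~\ref{prop:BU}, equation \eqref{eq:fixed} also gives $W_m=0$ and
\[
\dim_{\mathbb R}W_j\leq2(m+1)|\Omega_j|^k\leq2j|\Omega_j|^j\qquad(m<j\leq n).
\]
This contradicts that proposition.

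In view of \eqref{eq:gap}, we conclude that $\rc(A_v^{\otimes k})\geq m/2$. Since $m\geq k$ was arbitrary, the radius of comparison is infinite. In particular $A_v^{\otimes k}$ is not $\cZ$-stable.
\end{proof}

The \emph{growth rank} of a $\mathrm C^*$-algebra is the least $k$ for which its $k$th tensor power is $\cZ$-stable \cite{TomsGR}. Theorems A and B give the following.

\begin{corollary}
There is a minimal partial local homeomorphism whose Cuntz--Pimsner algebra has growth rank one for the trivial line bundle and infinite growth rank for another line bundle. Both algebras are simple, unital and stably finite, and their simplices of tracial states are affinely homeomorphic.
\end{corollary}

\end{document}
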